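\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\kb}{\bar k}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Solvable kernels over a finite field]
{Embedding problems with solvable kernel and the regular inverse
Galois problem over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over every finite field, an extension of a regular Galois
group by a solvable normal subgroup is again a regular Galois group.
\end{abstract}
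\maketitle

\section{Introduction}

A finite group is called \emph{regular} over a field $k$ if it is the
group of a Galois extension of $k(t)$ in which $k$ is algebraically
closed. By Hilbert's irreducibility theorem, a group which is regular
over $\FF_p$ is a Galois group over every global field of
characteristic $p$. The regular inverse Galois problem asks whether all
finite groups are regular over all fields. The answer is positive over
large fields, by work of Harbater and Pop \cite{Pop}, and Fried and
V\"olklein \cite{FV} showed that a given group is regular over $\FF_p$
for all but finitely many $p$. Over a fixed finite field the problem is
open.

Besides realizing simple groups, one has to pass from a group $H$ to its
extensions, which leads to embedding problems. Over a global field,
split embedding problems with nilpotent kernel can be solved. This is
the main step in Shafarevich's theorem on solvable groups
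\cite[\S 9.6]{NSW}. Non-split problems can be obstructed: for
$q\equiv 3 \pmod 4$, the field $\fq(\sqrt t)$ lies in no cyclic quartic
extension of $\fq(t)$. A known remedy is to look for a change of variable
$t=\phi(u)$ which kills the obstruction. Over $\Q$ this has succeeded for
particular central extensions, see \cite{Mestre94, Konig}. Over finite
fields, the results that we know of concern obstructions given by a
quaternion algebra, with $q$ odd. Mestre \cite{Mestre96} finds $\phi$
when $q\geq \delta^22^{\delta-3}$, where $\delta$ is the degree of the
ramification locus of the algebra. Boughattas \cite{Boughattas} does so
when that locus consists of rational points, one point of degree at most
two and one point of odd degree. In this note we remove the obstruction
for every solvable kernel and every finite field.

Let $k=\fq$ have characteristic $p$, and let $K=k(t)$. We write
$\Gamma_E$ for the absolute Galois group of a field $E$. A
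\emph{rational extension} of $K$ is a finite separable extension of the
form $k(u)$. A continuous homomorphism $\rho:\Gamma_K\to H$ to a finite
group is \emph{regular} if $\rho(\Gamma_{\kb K})=H$. Such a $\rho$ exists
exactly when $H$ is regular over $k$.

\begin{thm}\label{thm:main}
Let $q$ be any prime power, let $\pi:G\to H$ be a surjection of finite
groups with solvable kernel, and let $\rho:\Gamma_K\to H$ be regular.
Then there are a rational extension $K'$ of $K$ and a regular
homomorphism $\rho':\Gamma_{K'}\to G$ such that
\begin{equation}
\pi\circ\rho'=\rho|_{\Gamma_{K'}}.
\end{equation}
In particular, a finite group is regular over $\fq$ if and only if its
quotient by its largest solvable normal subgroup is regular over $\fq$.
\end{thm}

So if $H$ is regular over $\fq$, then so are all its finite central
extensions and all its finite Frattini covers, over the same field
$\fq$. For example, $A_n$ and $S_n$ are regular over every field
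\cite{Brink}, and hence all their extensions by solvable groups are
regular over every finite field. For an arbitrary $H$, the finite set of
primes excluded in \cite{FV} serves simultaneously for all extensions of
$H$ by solvable groups. In \S\ref{sec:nonabelian} we allow certain
non-abelian composition factors in the kernel as well. We do not realize
any new simple groups, and the problem remains open for general groups
with trivial solvable radical.

Theorem~\ref{thm:main} rests on the fact that changes of variable alone
can lower the cohomological dimension of $K$ from two to one:

\begin{thm}\label{thm:tower}
There is a tower $K\subset K_1\subset K_2\subset\cdots$ of rational
extensions such that every finite separable extension of
$K_\infty=\bigcup_n K_n$ has trivial Brauer group.
\end{thm}

The field $K_\infty$ then plays the part that $\Q^{\mathrm{ab}}$ plays in
the theorems of Iwasawa and Matzat, see \cite[Chapter IV]{MM}. To
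construct it, we need rational functions whose fibres over given points
contain only points of degree divisible by a given integer. When $q$ is
large, Weil's bound supplies a Kummer cover in which all the given
points are inert; this idea appears in \cite{Mestre96} and
\cite{Pollack}. When $q$ is small there are too few constants to choose
from. We get around this by first extracting roots of high order, which
turns each point into an eigenvector for a power of Frobenius. Additive
polynomials over $\fq$ then act on these points as scalars from a very
large field, and we apply Weil's bound over that field.

\section{Reduction to a problem on local degrees}

\subsection{The tower}

Both theorems will be deduced from the following statement, which is
proved in \S\ref{sec:degrees}.

\begin{prop}\label{prop:local}
Let $S$ be a finite set of places of $K$, and let $N\geq 1$. There is a
rational extension $K'$ of $K$ such that, at every place of $K'$ above
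$S$, the local degree of $K'/K$ is divisible by $N$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
List the places of $K$ as $v_1,v_2,\dots$, and put $K_0=K$. By
Proposition~\ref{prop:local}, applied to the rational function field
$K_{n-1}$, we may choose a rational extension $K_n/K_{n-1}$ whose local
degrees at all places above $v_1,\dots,v_n$ are divisible by $n!$.

Let $E/K_\infty$ be finite and separable, and let $\alpha\in\Br(E)$. Then
$\alpha$ comes from a class $\alpha_0\in\Br(E_0)$, where
$K\subset E_0\subset E$ and $d=[E_0:K]$ is finite. Let $a$ be the order
of $\alpha_0$. Take $n\geq a+d$ so large that every place where
$\alpha_0$ has a nonzero invariant lies above one of $v_1,\dots,v_n$.

At a place of $E_0K_n$ above one of $v_1,\dots,v_n$, the local degree
over $K$ is divisible by $n!$, while the local degree of $E_0/K$ divides
$d!$. Hence the local degree of $E_0K_n/E_0$ is divisible by $n!/d!$, and
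therefore by $a$. Restriction multiplies a local invariant by the local
degree, so all the invariants of $\alpha_0$ over $E_0K_n$ vanish. The
Brauer group of a global field injects into the sum of the Brauer groups
of its completions \cite[\S 8.1]{NSW}. Thus $\alpha_0$ is split by
$E_0K_n\subset E$, and $\alpha=0$.
\end{proof}

A field all of whose finite separable extensions have trivial Brauer
group has cohomological dimension at most one \cite[II, \S 3.1]{Serre}.
Cohomology commutes with the limit over the tower
\cite[I, \S 2.2]{Serre}, so for every finite $\Gamma_K$-module $M$ we get
\begin{equation}\label{eq:H2}
\varinjlim_n H^2(\Gamma_{K_n},M)=H^2(\Gamma_{K_\infty},M)=0.
\end{equation}

\subsection{Preserving regularity}

A change of variable may disconnect a cover. One preliminary change of
variable prevents this from happening later.

\begin{lem}\label{lem:regular}
Let $\rho:\Gamma_K\to H$ be regular. There is a rational extension
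$K^\flat$ of $K$ such that $\rho|_{\Gamma_{K'}}$ is regular for every
rational extension $K'$ of $K^\flat$.
\end{lem}

\begin{proof}
Let $Y\to\PP^1$ be the connected Galois cover over $\kb$ defined by
$\rho$. All pullbacks below are normalized. Choose $n>2|H|$ prime to
$p|H|$, and put
\begin{equation}
\psi(x)=x^n,\qquad \gamma(x)=\frac1{1-x},\qquad
\phi=\psi\circ\gamma\circ\psi\circ\gamma\circ\psi .
\end{equation}
Let $K^\flat=k(u)$ with $t=\phi(u)$. As $n$ is prime to $|H|$, the
successive pullbacks of $Y$ are connected. Hence every subcover of
$\phi^*Y$ has the form $\phi^*Z$ for a subcover $Z$ of $Y$.

We claim that $\phi^*Z$ has positive genus if $Z\to\PP^1$ has degree
$e\geq2$. Put $Z_0=Z$ and $Z_{i+1}=\gamma^*\psi^*Z_i$, so that
$\phi^*Z=\psi^*Z_2$, and let $\Delta_i$ be the branch locus of $Z_i$.
Then $\Delta_{i+1}\subset\gamma^{-1}\psi^{-1}(\Delta_i)$. If
$\Delta_0,\Delta_1,\Delta_2$ were all contained in $\{0,\infty\}$, we
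would get $\Delta_1\subset\{\infty\}$ and then $\Delta_2=\emptyset$,
because $\gamma^{-1}(0)=\infty$ and $\gamma^{-1}(\infty)=1$. This is
impossible, since $\PP^1_{\kb}$ is simply connected. So for some
$i\leq2$, the cover $Z_i$ has a branch point other than $0$ and $\infty$.
The map $\psi$ is \'etale above that point, so $\psi^*Z_i$ has at least
$n$ branch points. By the Riemann--Hurwitz formula, its genus $g$
satisfies $2g-2\geq n-2e>0$. The curve $\phi^*Z$ dominates $\psi^*Z_i$,
and the claim follows.

Now let $K'$ be a rational extension of $K^\flat$. By L\"uroth's theorem,
the intersection of $\kb K'$ with the function field of $\phi^*Y$ has
genus zero. By the claim it equals $\kb K^\flat$, and so
$\rho(\Gamma_{\kb K'})=H$.
\end{proof}

\subsection{Solvable kernels}\label{sec:solvable}

We now prove Theorem~\ref{thm:main}, by induction on $|\ker\pi|$. Suppose
that $\ker\pi\neq1$, and let $M\subset\ker\pi$ be a minimal normal
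subgroup of $G$. The inductive hypothesis applies to $G/M\to H$, so it
remains to treat $G\to G/M$. We may therefore assume that $\ker\pi=M$.
Being solvable, $M$ is an elementary abelian $\ell$-group for some prime
$\ell$, and $\Gamma_K$ acts on it through $\rho$.

Replace $K$ by the field $K^\flat$ of Lemma~\ref{lem:regular}. The
obstruction to lifting $\rho$ to $G$ is a class in $H^2(\Gamma_K,M)$, and
by \eqref{eq:H2} it vanishes over a rational extension. After replacing
$K$ by that extension, $\rho$ is still regular and has a lift
$\rho_1:\Gamma_K\to G$.

Let $L$ be the fixed field of $\ker\rho$. For any lift $\rho'$ of $\rho$,
the group $G_0=\rho'(\Gamma_{\kb K})$ satisfies $G_0M=G$. The subgroup
$G_0\cap M=\rho'(\Gamma_{\kb L})$ is normalized by $G_0$ and by the
abelian group $M$, hence by $G$. It is therefore trivial or equal to $M$.
Thus
\begin{equation}\label{eq:criterion}
\rho' \text{ is regular}\quad\Longleftrightarrow\quad
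\rho'(\Gamma_{\kb L})\neq1 .
\end{equation}
We may assume that $\rho_1(\Gamma_{\kb L})=1$, since otherwise we are
done. For any continuous $1$-cocycle $c:\Gamma_K\to M$, the map
$\rho'=c\cdot\rho_1$ is again a lift of $\rho$. By \eqref{eq:criterion},
it suffices to find $c$ which is nontrivial on $\Gamma_{\kb L}$.

Put $E=L(\mu_\ell)$ if $\ell\neq p$, and $E=L$ if $\ell=p$. Choose a
place $v$ of $K$ which splits completely in $E$, and a place $w$ of $E$
above it. Choose $a\in E$ with a simple pole at $w$ which is a unit at
the other places above $v$. The equation $X^\ell=a$, or $X^p-X=a$ when
$\ell=p$, defines a cyclic extension of $E$ of degree $\ell$. Composing
its character with an inclusion $\Z/\ell\Z\subset M$, we obtain
\[
f\in\operatorname{Hom}(\Gamma_E,M)=H^1(\Gamma_E,M),
\]
which is ramified at $w$ and at no other place above $v$.

Let $c$ represent the corestriction of $f$ to $\Gamma_K$. Its restriction
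to $\Gamma_E$ is the sum of the conjugates $gf$, for $g\in\Gal(E/K)$.
Among the places above $v$, the conjugate $gf$ is ramified only at $gw$.
Hence exactly one term of the sum is ramified at $w$, and $c$ is
nontrivial on an inertia group at $w$. That group lies in
$\Gamma_{\kb E}=\Gamma_{\kb L}$. This proves Theorem~\ref{thm:main}.
\qed

\subsection{Non-abelian kernels}\label{sec:nonabelian}

Matzat's argument for centreless kernels \cite[IV, \S 3]{MM} can be
combined with the above. Say that a non-abelian finite simple group $T$
has a \emph{genus zero realization} over $k$ if $\Aut(T)$ acts faithfully
on a smooth projective geometrically connected curve $Y/k$ such that
$Y/T$ has genus zero. If $T$ has no outer automorphisms, this just means
that $T$ is regular over $k$.

\begin{prop}
Theorem~\ref{thm:main} holds for every surjection $\pi:G\to H$ such that
each non-abelian composition factor of $\ker\pi$ has a genus zero
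realization over $k$.
\end{prop}

\begin{proof}
By the induction of \S\ref{sec:solvable}, we only have to treat the case
where $\ker\pi=M\cong T^r$ is a non-abelian minimal normal subgroup.
Again replace $K$ by $K^\flat$, and let $L$ be the fixed field of
$\ker\rho$. The group $G$ acts on $L$ through $H$, and on $Y^r$ through
$\Aut(M)=\Aut(T)\wr S_r$. The resulting action on the function field
$L(Y^r)$ is faithful, because $M$ acts faithfully on $Y^r$. Its fixed
field is $L((Y/T)^r)^H=K(V)$, where $V$ is a twisted form of $(\PP^1)^r$.
Since $H$ permutes the factors transitively, $V$ is the Weil restriction
of a conic over a field $A$ with $K\subset A\subset L$ and $[A:K]=r$.

By Theorem~\ref{thm:tower}, this conic splits over $AK_n$ for some $n$.
Moreover $K_n$ is linearly disjoint from $L$ over $K$, by
Lemma~\ref{lem:regular}. After replacing $K$ by $K_n$, the field $K(V)$
is thus purely transcendental over $K$. Hilbert's irreducibility theorem
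for the global field $K$, applied to $L(Y^r)/K(V)$, gives a surjective
lift $\rho':\Gamma_K\to G$ of $\rho$, see \cite[\S 16.4]{FJ}. The group
$G_0=\rho'(\Gamma_{\kb K})$ is normal in $G$ with cyclic quotient, and
$G_0M=G$. As $M$ is perfect, $G_0=G$.
\end{proof}

\section{Construction of additive polynomials}

\subsection{Two applications of Weil's bound}

We need the Riemann Hypothesis for curves in the following form, see
\cite[Theorem 2]{Katz}. Let $F$ be a field with $Q$ elements, let
$P\in F[X]$ be square-free of degree $n\geq1$, and let $\Theta$ be a
nontrivial character of $(F[X]/P)^\times$, extended by zero. Then
\begin{equation}\label{eq:weil}
\Big|\sum_{c\in F}\Theta(X+c)\Big|\leq(n-1)\sqrt Q .
\end{equation}
Throughout this section $\ell\neq p$ is a prime and
$\zeta=e^{2\pi i/\ell}$.

\begin{lem}\label{lem:nonpower}
Let $x_1,\dots,x_R\in\overline F$ be pairwise non-conjugate over $F$, and
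let $n$ be the sum of their degrees over $F$. Suppose that
$\mu_\ell\subset F(x_i)$ for each $i$, and let $a_i\in F(x_i)^\times$. If
$\sqrt Q\geq 2n\ell^R$, then there is $c\in F^\times$ such that, for
every $i$, the element $a_i(x_i+c)$ is not an $\ell$-th power in
$F(x_i)$.
\end{lem}

\begin{proof}
Let $P$ be the product of the minimal polynomials of the $x_i$, so that
$F[X]/P=\prod_iF(x_i)$. Let $\chi_i$ be a character of $F(x_i)^\times$ of
order $\ell$. We count the $c\in F$ with $\chi_i(a_i(x_i+c))=\zeta$ for
all $i$, by expanding these conditions in the $\ell^R$ characters
$\prod_i\chi_i^{j_i}$, $0\leq j_i<\ell$. The trivial character gives a
sum of at least $Q-n$, and \eqref{eq:weil} applies to all the others. So
the number of such $c$ is at least
\[
\frac{Q-n}{\ell^R}-(n-1)\sqrt Q\geq(n+1)\sqrt Q-n>1,
\]
and one of them is nonzero.
\end{proof}

\begin{lem}\label{lem:lambda}
Let $P\in k[X]$ be square-free with $P(0)\neq0$, let $a\in k[X]$ be prime
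to $P$, and let $j\geq1$. There is a polynomial $\lambda\in k[X]$ with
$\lambda\equiv a\pmod P$ and $\lambda(0)\neq0$, all of whose roots have
multiplicative order divisible by $\ell^j$.
\end{lem}

\begin{proof}
Take $F=\FF_{q^d}$ with $\ell^j\mid q^d-1$, and a character $\chi$ of
$F^\times$ of order $\ell$. For $c\in F$ put
\[
\lambda_c=\operatorname{N}_{F/k}(X-c)=\prod_{i=0}^{d-1}(X-c^{q^i})\in k[X].
\]
If $\chi(c)=\zeta$, then $c$ is not an $\ell$-th power in the cyclic
group $F^\times$, so $c$ and its conjugates have order divisible by
$\ell^j$. It is therefore enough to find $c$ with $\chi(c)=\zeta$ and
$\lambda_c\equiv a\pmod P$.

The norm $(F[X]/P)^\times\to(k[X]/P)^\times$ is onto, because both rings
are products of finite fields. Hence for a character $\omega$ of
$(k[X]/P)^\times$ and $0\leq i<\ell$, the character
\[
\Theta(g)=\chi^i(g(0))\,\omega(\operatorname{N}_{F/k}g)
\]
of $(F[X]/XP)^\times$ is nontrivial unless $i=0$ and $\omega=1$. Apart
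from that case, \eqref{eq:weil} gives
\[
\Big|\sum_{c\in F,\ cP(c)\neq0}\chi^i(c)\,\omega(\lambda_c)\Big|
\leq q^{d/2}\deg P .
\]
By orthogonality, the number of suitable $c$ is
\[
\frac{q^d}{\ell\,\#(k[X]/P)^\times}+O_P(q^{d/2}),
\]
which is positive when $d$ is large.
\end{proof}

\subsection{Eigenvectors of Frobenius}

For $x\in\kb$ write $\deg x=[k(x):k]$. Fix $B\geq1$ and let
$\sigma(x)=x^{q^B}$. Following Ore \cite{Ore}, we attach to
$\lambda=\sum_i b_iX^i\in k[X]$ the additive polynomial
\begin{equation}\label{eq:Lambda}
\Lambda(x)=\lambda(\sigma)(x)=\sum_i b_ix^{q^{Bi}}\in k[x].
\end{equation}
It is separable when $\lambda(0)\neq0$.

\begin{lem}\label{lem:additive}
Let $\lambda$ be as in Lemma~\ref{lem:lambda}.
\begin{enumerate}
\item[(a)] If $\sigma(y)=zy$ and $\sigma(z)=z$, then
$\Lambda(cy)=\lambda(z)cy$ for all $c\in k(z)$.
\item[(b)] If $w\neq0$ and $\Lambda(w)=0$, then $\ell^j\mid\deg w$.
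\end{enumerate}
\end{lem}

\begin{proof}
For (a), note that $\sigma$ fixes $k(z)$, so that $\sigma^i(cy)=z^icy$.
For (b), regard $\kb$ as a $k[X]$-module with $X$ acting as $\sigma$. The
annihilator of $w$ is a proper ideal containing $\lambda$ and
$X^{\deg w}-1$. These two polynomials therefore have a common root, whose
order divides $\deg w$ and is divisible by $\ell^j$.
\end{proof}

\section{Divisibility of the local degrees}\label{sec:degrees}

It remains to prove Proposition~\ref{prop:local}. Call a finite set
$S\subset\PP^1(\kb)$ \emph{admissible} if it is stable under conjugation
over $k$ and contains no point of $\PP^1(k)$. The preimage of an
admissible set under a nonconstant $\phi\in k(x)$ is again admissible.

\begin{prop}\label{prop:residue}
For every $N\geq1$ and every admissible set $S$, there is a nonconstant
separable $\phi\in k(x)$ such that
\begin{equation}\label{eq:divisible}
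N\mid[k(x):k(\phi(x))]\qquad\text{for all points } x\in\phi^{-1}(S).
\end{equation}
\end{prop}

This implies Proposition~\ref{prop:local}. Indeed, identify the given
places with a finite conjugation-stable set $S\subset\PP^1(\kb)$, and put
\[
f(x)=x^{pN}+x,\qquad g(x)=x+\frac1{x^q-x}.
\]
Both maps are separable, and $g$ sends all of $\PP^1(k)$ to $\infty$.
Hence the set $S'=g^{-1}\big(f^{-1}(S)\setminus\{\infty\}\big)$ is
admissible. Choose $\phi$ for $S'$ as in Proposition~\ref{prop:residue},
and define $K'=k(u)$ by $t=f(g(\phi(u)))$. Let $x$ be a point above $S$.
If $g(\phi(x))=\infty$, then its ramification index is divisible by $pN$.
Otherwise $\phi(x)\in S'$, and its residue degree is divisible by $N$.

We prove Proposition~\ref{prop:residue} by induction on $N$, for all $S$
at once. The cases $N=1$ and $S=\emptyset$ are trivial. If $\phi_1$ works
for $(N_1,S)$ and $\phi_2$ works for $(N_2,\phi_1^{-1}(S))$, then
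$\phi_1\circ\phi_2$ works for $(N_1N_2,S)$. So we may take $N$ to be
prime.

\subsection{The case $N=p$}

Choose $D$ with $S\subset\FF_{q^D}$, and let $\phi(x)=x^{q^D}-x$. If
$\phi(x)=\theta\in S$, then $x^{q^{Di}}=x+i\theta$ for all $i\geq0$. As
$\theta\neq0$, the point $x$ has degree $p$ over $\FF_{q^D}$. That degree
divides the degree of $x$ over the subfield $k(\theta)$, which gives
\eqref{eq:divisible}.

\subsection{Extracting roots}

From now on $N=\ell\neq p$ is prime. We first replace $S$ by its preimage
under a map which works for $\ell-1$. Then $\ell-1$ divides $\deg\theta$
for all $\theta\in S$, so that
\begin{equation}\label{eq:mu}
\mu_\ell\subset k(\theta)\qquad\text{for all }\theta\in S .
\end{equation}

Choose an even $D$ with $S\subset\FF_{q^D}$, and put $m=q^D-1$. This
number is odd or divisible by $4$. So by the binomial theorem, for every
prime $r\mid m$ and every $d\geq1$, the $r$-adic valuation satisfies
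\begin{equation}\label{eq:lte}
v_r(q^{Dd}-1)=v_r\big((1+m)^d-1\big)=v_r(m)+v_r(d).
\end{equation}
The order of any $x\in\kb^\times$ divides $q^{D\deg x}-1$. Hence
\eqref{eq:lte} shows that
\begin{equation}\label{eq:order}
\ord x\mid m\deg x\qquad\text{whenever $\ord x$ divides a power of $m$.}
\end{equation}

Let $s\geq2$ be a large integer, to be fixed below, and set
\begin{equation}
S_1=\{y\in\kb:\ y^{m^{2s-1}}\in S\}\subset\mu_{m^{2s}},\qquad
B=Dm^{s-1}.
\end{equation}
By \eqref{eq:lte} we have $q^B-1=m^sh$ with $h$ prime to $m$. Let
$\sigma(x)=x^{q^B}$, and for $y\in S_1$ put
\[
z(y)=\sigma(y)/y=y^{m^sh}\in k(y).
\]

\begin{lem}\label{lem:roots}
For $y\in S_1$, the element $z=z(y)$ satisfies $\sigma(z)=z$ and
$\deg z\geq2^{s-1}$. The set $S_1$ consists of at most $m(2s+1)^m$
conjugacy classes over $k$.
\end{lem}

\begin{proof}
We have $z^{m^s}=1$ and $m^s\mid q^B-1$, so $\sigma(z)=z$. Next,
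$\theta=y^{m^{2s-1}}\in S$ satisfies $\theta\neq1$ and $\theta^m=1$.
Therefore $z^{m^{s-1}}=\theta^h\neq1$, and there is a prime $r\mid m$
with $v_r(\ord z)>(s-1)v_r(m)$. By \eqref{eq:order},
\[
v_r(\deg z)>(s-2)v_r(m)\geq s-2,
\]
and so $\deg z\geq r^{s-1}\geq2^{s-1}$.

Finally, for each $e\mid m^{2s}$ there are at most $e$ elements of order
$e$. By \eqref{eq:order} each of them has at least $e/m$ conjugates, so
they form at most $m$ classes. The number of divisors of $m^{2s}$ is
$\prod_{r\mid m}(2sv_r(m)+1)\leq(2s+1)^m$.
\end{proof}

\subsection{Choosing the scalars}

Let $z_1,\dots,z_g$ represent the conjugacy classes over $k$ of the
elements $z(y)$, $y\in S_1$. The map $y\mapsto z(y)$ commutes with
conjugation, so in each conjugacy class of $S_1$ we can pick one element
$y$ with $z(y)\in\{z_1,\dots,z_g\}$. Let $Y_i$ be the set of chosen
elements with $z(y)=z_i$, and put $F_i=k(z_i)$.

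The elements $1/y$, $y\in Y_i$, are pairwise non-conjugate over $F_i$.
The field $F_i(1/y)=k(y)$ contains $\mu_\ell$, by \eqref{eq:mu}. The sum
of the degrees of these elements over $F_i$ is at most
$\#S_1\leq m^{2s}$. By Lemma~\ref{lem:roots},
\[
\#Y_i\leq m(2s+1)^m,\qquad \sqrt{\#F_i}\geq2^{2^{s-2}} .
\]
As $m$ and $\ell$ do not depend on $s$, we may fix $s$ so large that
\begin{equation}
2^{2^{s-2}}\geq 2m^{2s}\ell^{\,m(2s+1)^m}.
\end{equation}
Now apply Lemma~\ref{lem:nonpower} over $F_i$ to the points $1/y$, with
the multipliers $y$. It gives $c_i\in F_i^\times$ such that
\begin{equation}\label{eq:nonpower}
1+c_iy\ \text{ is not an $\ell$-th power in $k(y)$,}\qquad
\text{for all }y\in Y_i .
\end{equation}

\subsection{The polynomial $\phi$}

Choose $j$ so large that $\ell^j\nmid\deg y$ for all $y\in S_1$. Let $P$
be the product of the minimal polynomials of $z_1,\dots,z_g$ over $k$. It
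is square-free and $P(0)\neq0$. By the Chinese remainder theorem there is
$a\in k[X]$ with $a(z_i)=1/c_i$ for all $i$, and this $a$ is prime to
$P$. Take $\lambda$ as in Lemma~\ref{lem:lambda}, and $\Lambda$ as in
\eqref{eq:Lambda}. By Lemma~\ref{lem:additive}(a),
\begin{equation}\label{eq:preimage}
\Lambda(c_iy)=y\qquad\text{for all }y\in Y_i .
\end{equation}
We claim that the polynomial
\begin{equation}
\phi(x)=\Lambda(x^\ell-1)^{m^{2s-1}}
\end{equation}
satisfies \eqref{eq:divisible}. It has coefficients in $k$, and it is
separable because $p\nmid\ell m$ and $\lambda(0)\neq0$.

Let $x\in\phi^{-1}(S)$, and put $y=\Lambda(x^\ell-1)\in S_1$. Then
$k(\phi(x))\subset k(y)\subset k(x)$, so it suffices to show that $\ell$
divides $[k(x):k(y)]$. After replacing $x$ by a conjugate, we may assume
that $y\in Y_i$ for some $i$. Since $c_i\in F_i\subset k(y)$, the element
\[
w=x^\ell-1-c_iy
\]
lies in $k(x)$, and $\Lambda(w)=0$ by \eqref{eq:preimage}. There are two
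cases:
\begin{itemize}
\item If $w=0$, then $x^\ell=1+c_iy$, and $[k(x):k(y)]=\ell$ by
\eqref{eq:nonpower}.
\item If $w\neq0$, then Lemma~\ref{lem:additive}(b) shows that $\ell^j$
divides $\deg w$, and hence $\deg x$. As $\ell^j\nmid\deg y$, the degree
$[k(x):k(y)]$ is divisible by $\ell$.
\end{itemize}
This proves Proposition~\ref{prop:residue}, and with it
Proposition~\ref{prop:local} and Theorems~\ref{thm:main}
and~\ref{thm:tower}.\qed

\begin{thebibliography}{99}

\bibitem{Boughattas} E.~Boughattas,
\emph{Unirationality and $R$-equivalence for conic bundles over
quasi-finite fields}, arXiv:2410.19686.

\bibitem{Brink} D.~Brink,
\emph{On alternating and symmetric groups as Galois groups},
Israel J. Math. \textbf{142} (2004), 47--60.

\bibitem{FJ} M.~D.~Fried and M.~Jarden,
\emph{Field Arithmetic}, 3rd ed., Springer, 2008.

\bibitem{FV} M.~D.~Fried and H.~V\"olklein,
\emph{The inverse Galois problem and rational points on moduli spaces},
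Math. Ann. \textbf{290} (1991), 771--800.

\bibitem{Katz} N.~M.~Katz,
\emph{An estimate for character sums},
J. Amer. Math. Soc. \textbf{2} (1989), 197--200.

\bibitem{Konig} J.~K\"onig,
\emph{Covering groups of $M_{22}$ as regular Galois groups over $\Q$},
arXiv:2012.11302.

\bibitem{MM} G.~Malle and B.~H.~Matzat,
\emph{Inverse Galois Theory}, Springer, 1999.

\bibitem{Mestre94} J.-F.~Mestre,
\emph{Construction d'extensions r\'eguli\`eres de $\Q(T)$ \`a groupes de
Galois $SL_2(\FF_7)$ et $\widetilde M_{12}$},
C. R. Acad. Sci. Paris S\'er. I \textbf{319} (1994).

\bibitem{Mestre96} J.-F.~Mestre,
\emph{Annulation, par changement de variable, d'\'el\'ements de
$\mathrm{Br}_2(k(x))$ ayant quatre p\^oles},
C. R. Acad. Sci. Paris S\'er. I \textbf{322} (1996); see also the account
in \cite[\S 1]{Boughattas}.

\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg,
\emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

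\bibitem{Ore} O.~Ore,
\emph{On a special class of polynomials},
Trans. Amer. Math. Soc. \textbf{35} (1933), 559--584.

\bibitem{Pollack} P.~Pollack,
\emph{An explicit approach to Hypothesis H for polynomials over a finite
field}, in: Anatomy of Integers, CRM Proc. Lecture Notes \textbf{46},
Amer. Math. Soc., 2008, 259--273.

\bibitem{Pop} F.~Pop,
\emph{Embedding problems over large fields},
Ann. of Math. (2) \textbf{144} (1996), 1--34.

\bibitem{Serre} J.-P.~Serre,
\emph{Galois Cohomology}, Springer, 1997.

\end{thebibliography}

\end{document}
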